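\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\vc}{vc}

\title{Maximum Cliques in Unit Disk Graphs in $\widetilde O(n^{4/3})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{unit disk graph} $U(S)$ of a set $S$ of $n$ sites in the plane joins two sites whenever their distance is at most $1$. A triangle in $U(S)$ can be found in $O(n\log n)$ time. Finding a \emph{maximum clique} is a classical polynomial-time problem, but after several improvements since 1990 the best running time was still $n^{7/3+o(1)}$.

We find a maximum clique of $U(S)$ in $O(n^{4/3}\log^3 n)$ expected time. This is the first subquadratic algorithm for the problem. More generally, a clique of size $k$ can be found in $O(n\log n+nk^{1/3}\log^3k)$ expected time, and $k$ sites of minimum diameter in $O(n\log n+nk^{1/3}\log^4k)$ expected time. The algorithm computes no matchings or flows. It encodes all the relevant vertex cover problems in one permutation, and it computes this permutation by divide and conquer in two dual planes.
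\end{abstract}

\section{Introduction}

How large is the largest clique in a given graph? In general the question is NP-hard, and even for cliques of size three no near-linear algorithm is known. Geometry can change this. Kaplan, Klost, Mulzer, Roditty, Seiferth, and Sharir~\cite{KKMRSS19} showed that triangles, shortest triangles, and the girth of a disk graph can all be computed in $O(n\log n)$ expected time, although the graph may have quadratically many edges. Their algorithms use the fact that a disk graph without a triangle is sparse. This is of no help when we look for a large clique. It is then unclear whether the problem can be solved faster than the graph can be written down, even if all disks have the same radius.

Let $S\subset\R^2$ be a set of $n$ \emph{sites}. The \emph{unit disk graph} $U(S)$ has vertex set $S$ and an edge $st$ whenever $|st|\le 1$. A clique is thus a subset of diameter at most $1$. We write $\omega$ for the size of a maximum clique.

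Clark, Colbourn, and Johnson~\cite{CCJ90} computed $\omega$ in $O(n^{4.5})$ time, by solving a bipartite matching problem for each pair of sites. The methods of Aggarwal, Imai, Katoh, and Suri~\cite{AIKS91} give $O(n^{3.5}\log n)$, and those of Eppstein and Erickson~\cite{EE94} give $O(n^3\log n)$. Espenant, Keil, and Mondal~\cite{EKM23} reached $O(n^{2.5}\log n)$. By an observation of Chan, almost-linear time flow algorithms lower this to $n^{7/3+o(1)}$; see~\cite{TW25}. Tkachenko and Wang~\cite{TW25} obtained the output-sensitive bound $O(n\log n+n\omega^{4/3+o(1)})$. These are the best exact bounds that we know of. Near-linear time has been achieved for approximation~\cite{Gao26}, and for exact cliques in some other geometric classes~\cite{Tis15,MPS26,KoM26}. For the setting in which only the graph is given, see~\cite{RS03,FFP26}, and for disks of different radii, see~\cite{Bonamy21,KM25}.

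We show that a maximum clique of $U(S)$ can be found in $O(n^{4/3}\log^3n)$ expected time (Theorem~\ref{thm:main}). This saves a factor of $n$. It is about the time that the previous best algorithm spends on just one of its matching problems. As consequences, we can find a clique of size $k$ in $O(n\log n+nk^{1/3}\log^3k)$ expected time, and $k$ sites of minimum diameter in $O(n\log n+nk^{1/3}\log^4k)$ expected time (Theorems~\ref{thm:k} and~\ref{thm:diam}). The latter problem goes back to~\cite{AIKS91,EE94}.

The proof has three steps. First, we show that $\omega$ can be read off from shortest paths in an arrangement of $2n$ curves, where a path pays for each curve that it crosses. All these distances are encoded by a single permutation. Second, we show that the same distances arise from two different drawings, one in each of two dual planes. We may therefore split a subproblem in whichever plane is more convenient. Third, we use this freedom to compute the permutation without constructing any arrangement of quadratic size.

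Several ingredients are known. The reduction of cliques to bipartite vertex covers originates in~\cite{CCJ90}, and vertical slabs are used for it by Keil and Mondal~\cite{KM25}. Representing distance matrices by permutations, and multiplying them in this form, is due to Tiskin~\cite{Tis15}, who applied it to cliques in circle graphs. Using a hierarchical cutting first in the primal and then in the dual plane is the standard approach to Hopcroft's problem~\cite{Cha93,Mat93}. Our contribution is to make these tools work together on an optimization problem whose solution runs through many cells of the cutting.

We use the real RAM with the floor function, and we assume that semialgebraic predicates of constant complexity can be evaluated in constant time. We also assume \emph{general position}. Section~\ref{sec:genpos} says what this means and how to enforce it symbolically, so the results hold for all inputs.

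\section{Finding a Maximum Clique with a Wire Diagram}

We first study certain arrangements of curves in the abstract. Then we associate such an arrangement with $U(S)$.

\subsection{Distances in a Diagram}

A \emph{diagram} consists of a closed topological disk and $N$ \emph{wires}. Two boundary points, the \emph{bottom pole} and the \emph{top pole}, split the boundary into an \emph{entry side} and an \emph{exit side}. A wire is a simple curve that runs through the interior from the entry side to the exit side. All endpoints and poles are distinct, and two wires cross wherever they meet. Each wire cuts the disk into a \emph{lower} and an \emph{upper part}, named after the pole they contain. Every wire is red or blue, and we require the following.
\begin{description}
\item[(D1)] Two wires of the same color cross at most once.
\item[(D2)] A red and a blue wire cross at most twice. If they cross twice, then the red wire starts and ends below the blue wire, and we call the pair a \emph{lens}.
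\end{description}
The \emph{home} of a red wire is its upper part, and the home of a blue wire is its lower part. By (D1) and (D2),
\begin{equation}\label{eq:home}
\text{no wire has an arc inside the home of another wire $\gamma$ with both ends on $\gamma$.}
\end{equation}

The endpoints divide each side into \emph{gaps} $0,\dots,N$, numbered from the bottom. Let $d(i,j)$ be the minimum number of wire crossings on a path from entry gap $i$ to exit gap $j$. With respect to $(i,j)$, a wire is \emph{separating} if the two gaps lie in different parts of it, and \emph{free} if both gaps lie in its home. Let $\sep(i,j)$ be the number of separating wires. Let $L(i,j)$ be the bipartite graph whose vertices are the free wires and whose edges are the lenses among them. We write $\vc(\cdot)$ for the size of a minimum vertex cover.

\begin{lemma}\label{lem:formula}
In every diagram, $d(i,j)=\sep(i,j)+2\vc(L(i,j))$.
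\end{lemma}

\begin{proof}
Consider a path between the two gaps, and let $X$ be the set of free wires that it crosses. The path crosses each separating wire at least once and each wire of $X$ at least twice. For a lens, the lower part of the red wire and the upper part of the blue wire form a connected set that contains both poles. The path must meet this set. Hence $X$ is a vertex cover of $L(i,j)$, which proves ``$\ge$''.

Conversely, let $X$ be a minimum vertex cover, and let $Y$ be the set of the other free wires. A red wire of $Y$ starts and ends below every blue wire of $Y$, and they form no lens, so they do not cross. Thus the union of the closed lower parts of the red wires of $Y$ is disjoint from the union of the closed upper parts of the blue wires of $Y$. The two gaps split the boundary into a lower and an upper arc. The first union misses the upper arc, and the second misses the lower arc. So the two unions do not separate the gaps, and some path between the gaps avoids all wires of $Y$. Let $P$ be such a path with the fewest crossings. We may take $P$ to be simple.

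Suppose that $P$ enters the home of a wire $\gamma$ at a point $u$ and next leaves it at a point $v$. The pieces of $P$ and $\gamma$ between $u$ and $v$ bound a disk $Z$ in the home of $\gamma$. A wire that enters $Z$ through $\gamma$ must leave $Z$ through $P$, by~\eqref{eq:home}. Now replace the piece of $P$ by a path that runs alongside $\gamma$, just outside its home. No other wire is crossed more often than before, and two crossings with $\gamma$ disappear. This contradicts the choice of $P$.

So $P$ never leaves a home after entering it. Therefore $P$ crosses each separating wire once and each wire of $X$ at most twice, and it crosses no other wire.
\end{proof}

The \emph{type} of a diagram consists of the colors, the orders of the wires on the two sides, and the set of lenses. By Lemma~\ref{lem:formula}, the function $d$ depends only on the type. The next lemma shows that it can be stored in linear space.

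\begin{lemma}\label{lem:perm}
There is a unique permutation $\pi$ of $\{1,\dots,N\}$ such that, for all $i,j$,
\begin{equation}\label{eq:perm}
d(i,j)=i+j-2\,|\{k\le i:\pi(k)\le j\}|.
\end{equation}
If a wire belongs to no lens, then $\pi$ maps its rank on the entry side to its rank on the exit side. On the remaining ranks, $\pi$ acts as the permutation of the diagram without this wire.
\end{lemma}

\begin{proof}
For $1\le i,j\le N$, put
\[
\mu(i,j)=\tfrac12\bigl(d(i-1,j)+d(i,j-1)-d(i-1,j-1)-d(i,j)\bigr).
\]
This is an integer, since $d(i,j)\equiv\sep(i,j)\equiv i+j\pmod 2$. It is nonnegative, since optimal paths for $(i-1,j)$ and $(i,j-1)$ intersect and we can exchange their tails. If $i$ or $j$ is $0$ or $N$, all free wires have the same color. Hence $d(0,j)=j$, $d(i,0)=i$, $d(N,j)=N-j$, and $d(i,N)=N-i$. By telescoping, all row and column sums of $\mu$ equal $1$. So $\mu$ is the matrix of a permutation $\pi$, and telescoping again gives~\eqref{eq:perm}. Uniqueness holds because $d$ determines $\mu$.

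The right side of~\eqref{eq:perm} counts the indices $k$ for which exactly one of $k\le i$ and $\pi(k)\le j$ holds. By Lemma~\ref{lem:formula}, a wire that is in no lens contributes to $d(i,j)$ only through $\sep(i,j)$. Together with uniqueness, this gives the second claim.
\end{proof}

We call $\pi$ the \emph{permutation of the diagram}. To combine such permutations, we need the following result. For a permutation $\pi$ of $\{1,\dots,N\}$ and $0\le i,j\le N$, let $\pi^\Sigma(i,j)=|\{k>i:\pi(k)\le j\}|$.

\begin{lemma}[Tiskin~\cite{Tis15}]\label{lem:tiskin}
For any permutations $\pi_1,\pi_2$ of $\{1,\dots,N\}$, there is a permutation $\pi$ with $\pi^\Sigma(i,j)=\min_k\bigl(\pi_1^\Sigma(i,k)+\pi_2^\Sigma(k,j)\bigr)$ for all $i,j$. It can be computed in $O(N\log N)$ time.
\end{lemma}

A \emph{front} is a simple curve through the interior, from pole to pole, that crosses every wire exactly once and avoids the crossings between wires. It splits the diagram into two diagrams. We use the index $1$ for the one on the entry side and the index $2$ for the other.

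\begin{lemma}\label{lem:front}
For a diagram that is split by a front, $d(i,j)=\min_k\bigl(d_1(i,k)+d_2(k,j)\bigr)$, and $\pi$ can be computed from $\pi_1$ and $\pi_2$ in $O(N\log N)$ time. For given $i,j$, a minimizing $k$ can be found in $O(N)$ time. Minimum vertex covers $X_1$ of $L_1(i,k)$ and $X_2$ of $L_2(k,j)$ then yield a minimum vertex cover of $L(i,j)$ in $O(N)$ time.
\end{lemma}

\begin{proof}
Concatenating paths gives ``$\le$''. For ``$\ge$'', take an optimal path, and let $u$ and $v$ be its first and last points on the front. Every wire that crosses the front between $u$ and $v$ separates these two points. So we may follow the front from $u$ to $v$ at no extra cost, and the path then passes the front in a single gap.

Equation~\eqref{eq:perm} can be written as $d(i,j)=i-j+2\pi^\Sigma(i,j)$. Hence $\pi$ is the permutation from Lemma~\ref{lem:tiskin}. One row of $d_1$ and one column of $d_2$ can be listed in $O(N)$ time, which gives $k$.

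Let $X$ consist of those wires of $L(i,j)$ that are in $X_1\cup X_2$ or whose home does not contain gap $k$ of the front. Consider a lens of $L(i,j)$ such that both homes contain gap $k$. Its red wire is below its blue wire on the front, so both crossings lie on the same side of the front. The lens is then covered by $X_1$ or $X_2$. Thus $X$ is a vertex cover. In the sum
\[
d(i,j)=\sep_1(i,k)+\sep_2(k,j)+2|X_1|+2|X_2|,
\]
each wire of $X$ is counted at least twice, and each wire that separates $(i,j)$ is counted at least once. By Lemma~\ref{lem:formula}, $X$ is minimum.
\end{proof}

\subsection{The Diagram of a Unit Disk Graph}

Write $s=(x_s,y_s)$ and $u(\theta)=(\cos\theta,\sin\theta)$. For each site $s\in S$, we take as a red and a blue wire the graphs of the functions
\[
f^-_s(\theta)=\langle s,u(\theta)\rangle-\tfrac12
\qquad\text{and}\qquad
f^+_s(\theta)=\langle s,u(\theta)\rangle+\tfrac12,
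\qquad \theta\in[0,\pi].
\]
We draw them in a tall rectangle, with the entry side at $\theta=0$. Two wires of the same color cross once. We have $f^-_s(\theta)>f^+_t(\theta)$ if and only if $\langle s-t,u(\theta)\rangle>1$. These directions form an arc shorter than a half circle, so they meet $[0,\pi]$ in an interval. Hence we have a diagram $\W(S)$ with $2n$ wires.

\begin{lemma}\label{lem:clique}
In $\W(S)$, we have $\omega=n-\frac12\min_i d(i,2n-i)$. For a minimizing $i$, a minimum vertex cover of $L(i,2n-i)$ yields a maximum clique in $O(n)$ time.
\end{lemma}

\begin{proof}
Let $c$ be a height in entry gap $i$. Since $f^\pm_s(\pi)=-f^\mp_s(0)$, the height $-c$ lies in exit gap $2n-i$. Let $S_c=\{s\in S:|x_s-c|<\frac12\}$. Both wires of a site in $S_c$ are free, and both wires of any other site are separating. For $s,t\in S_c$, the wires $f^-_s$ and $f^+_t$ form a lens if and only if $|st|>1$ and $y_s>y_t$. By Lemma~\ref{lem:formula},
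\[
n-\tfrac12 d(i,2n-i)=|S_c|-\vc(L(i,2n-i)).
\]
Take a minimum vertex cover, and remove from $S_c$ every site that has a wire in it. Two sites of $S_c$ at distance more than $1$ have different $y$-coordinates and give rise to a lens. So the remaining sites form a clique, of size at least $|S_c|-\vc(L(i,2n-i))$.

It remains to find a height $c$ for which this number is at least $\omega$. Let $Q$ be a maximum clique. By general position, its diameter is less than $1$, so $Q$ lies in the interior of a set of diameter $1$. Every planar set of diameter $1$ is contained in a convex body of constant width $1$~\cite{Egg58}. Let $K$ be such a body with $Q$ in its interior. It has diameter $1$, and its projection to the $x$-axis is an interval $[c-\frac12,c+\frac12]$. After a slight translation of $K$, no site has $x$-coordinate $c\pm\frac12$.

Each site of $S_c$ lies in $K$, vertically above $K$, or vertically below $K$. Let $X$ contain $f^-_s$ for the sites $s$ above $K$ and $f^+_t$ for the sites $t$ below $K$. Then $|X|\le|S_c|-\omega$. Suppose that a lens $(f^-_s,f^+_t)$ with $s,t\in S_c$ is not covered by $X$. Then we can move $s$ up into $K$ and $t$ down into $K$, possibly by distance zero. As $y_s>y_t$, this does not decrease $|st|$. So $K$ contains two points at distance more than $1$, a contradiction. Thus $X$ is a vertex cover.
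\end{proof}

Given the permutation of $\W(S)$, we can evaluate~\eqref{eq:perm} for all pairs $(i,2n-i)$ in $O(n\log n)$ time. Our task is therefore to compute this permutation.

\section{Drawing a Diagram in Two Planes}

We now describe the subproblems of our algorithm. They live in two copies of $\R^2$, the \emph{red plane} and the \emph{blue plane}. We are given a finite set $A$ of \emph{red sites} in the first, a finite set $B$ of \emph{blue sites} in the second, and a strictly concave function $\varphi\colon\R\to\R$ whose graph is semialgebraic of constant complexity. These will be chosen in Section~\ref{sec:initial}.

\subsection{Cells and Boxes}

For points $z$ and $w$ in different planes, let
\[
F(z,w)=y_z+y_w-\varphi(x_z+x_w).
\]
Each point $w$ defines a \emph{curve} $\gamma_w=\{z:F(z,w)=0\}$ in the other plane, and we call $w$ its \emph{center}. This curve is the graph of $x\mapsto\varphi(x+x_w)-y_w$. Since $F$ is symmetric, $z$ lies above $\gamma_w$ if and only if $w$ lies above $\gamma_z$. Two distinct curves with $x_w=x_{w'}$ are disjoint. If $x_w<x_{w'}$, the difference $\gamma_w-\gamma_{w'}$ is strictly increasing, by strict concavity. Hence, reading from left to right,
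\begin{equation}\label{eq:cross}
\text{if $x_w<x_{w'}$, then $\gamma_w$ meets $\gamma_{w'}$ at most once, and there it passes above $\gamma_{w'}$.}
\end{equation}

A \emph{cut} is a vertical line or a curve. A \emph{cell} is a nonempty bounded intersection of finitely many open sides of cuts. By~\eqref{eq:cross}, a cell projects to an interval of the $x$-axis, and its closure is a topological disk. The closure of this interval is the \emph{range} of the cell. A \emph{trapezoid} is a cell that is defined by two vertical lines, a bottom curve, and a top curve.

A cut is \emph{admissible} for a cell in the other plane if it is a vertical line, or if it is a curve $\gamma_w$ with $x_w$ outside the range of that cell. A \emph{box} is a pair $(\Delta,\Delta^*)$ of a cell $\Delta$ in the red plane and a cell $\Delta^*$ in the blue plane, such that each is defined by cuts that are admissible for the other. The \emph{sites of the box} are the red sites $p\in\Delta$ whose curve meets $\Delta^*$ and the blue sites $q\in\Delta^*$ whose curve meets $\Delta$. All these definitions are symmetric in the two colors, so each of the following statements also holds with the colors exchanged.

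\begin{lemma}\label{lem:sides}
Let $(\Delta,\Delta^*)$ be a box. There are two poles that split $\partial\Delta$ into an entry side and an exit side, such that the following holds for every $w$ with $x_w$ in the range of $\Delta^*$.
\begin{enumerate}
\item[(a)] The function $F(\cdot,w)$ strictly increases along both sides, from the bottom pole to the top pole.
\item[(b)] If $\gamma_w$ meets $\Delta$, then it does so in a single arc, whose left end is on the entry side and whose right end is on the exit side.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:cross}, $F(\cdot,w)$ is strictly monotone along every admissible cut, in a direction that does not depend on $w$. The level sets of $F(\cdot,w)$ are the vertical translates of $\gamma_w$. Each of them meets each defining cut of $\Delta$ at most once, and crosses it there. So it meets the closure of $\Delta$ in at most one arc, and it meets $\partial\Delta$ only at the ends of this arc. Thus $F(\cdot,w)$ takes each value at most twice on $\partial\Delta$. It follows that it has exactly one local minimum and one local maximum on $\partial\Delta$. These are the poles. They do not depend on $w$, as they are the points where the direction of monotonicity changes. Let the entry side be the side on which $F(\cdot,w)$ increases in clockwise direction. Since $F(\cdot,w)$ is larger above $\gamma_w$ than below it, this is the side where $\gamma_w$ enters $\Delta$ when traversed from left to right.
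\end{proof}

Note that the sides of $\Delta$ stay the same when $\Delta^*$ is replaced by a smaller cell.

\subsection{The Two Drawings of a Box}

Fix a box $(\Delta,\Delta^*)$. For a blue site $q$ of the box, let $z_q$ and $z'_q$ be the points where $\gamma_q$ enters and leaves $\Delta$. For a red site $p$ of the box, let $w_p$ and $w'_p$ be the points where $\gamma_p$ enters and leaves $\Delta^*$. The curves $\gamma_{w_p}$ and $\gamma_{w'_p}$ both pass through $p$.

The \emph{red drawing} of the box lies in $\Delta$. The wire of a blue site $q$ is the \emph{chord} $\gamma_q\cap\Delta$. The wire of a red site $p$ is a \emph{tent} with \emph{tip} $p$. Its \emph{left arm} follows $\gamma_{w_p}$ from the entry side to $p$, and its \emph{right arm} follows $\gamma_{w'_p}$ from $p$ to the exit side.

The \emph{blue drawing} lies in $\Delta^*$ and is defined in the same way, with chords for the red sites and tents for the blue sites. We read the blue drawing upside down, that is, with its two poles exchanged.

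\begin{lemma}\label{lem:dual}
The two drawings of a box are diagrams, and they have the same type. A red site $p$ and a blue site $q$ form a lens if and only if the wire of $p$ starts and ends below the wire of $q$ and $F(p,q)>0$.
\end{lemma}

\begin{proof}
Consider the red drawing. Two chords cross at most once. For $z\in\Delta$, the function $F(z,\cdot)$ is strictly monotone along each side of $\Delta^*$, by Lemma~\ref{lem:sides}(a). Hence two left arms are disjoint, and so are two right arms. The left arm of $p$ can meet the right arm of $p'$ only if $x_{p'}<x_p$, and then at most once. So two tents cross at most once, and (D1) holds.

Suppose that the left arm of $p$ meets the chord of $q$ in a point $z\in\Delta$. Then $\gamma_z$ passes through both $w_p$ and $q$. Since $w_p$ is on the entry side of $\Delta^*$, it is the left end of the arc $\gamma_z\cap\Delta^*$. Hence $x_{w_p}<x_q$, and by~\eqref{eq:cross} the arm passes above the chord at $z$. In the same way, a right arm can only pass below a chord. This gives (D2). It also shows that a tent which starts and ends below a chord crosses it exactly if its tip is above the chord, that is, if $F(p,q)>0$.

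Next, we describe the order on the entry side. The tent of $p$ starts at the zero of the increasing function $F(\cdot,w_p)$, and this function grows when $w_p$ moves up the entry side of $\Delta^*$. Therefore:
\begin{itemize}
\item $q$ is below $q'$ if and only if $z_q$ is lower than $z_{q'}$ on the entry side of $\Delta$;
\item $p$ is below $p'$ if and only if $w_p$ is higher than $w_{p'}$ on the entry side of $\Delta^*$;
\item $p$ is below $q$ if and only if $F(z_q,w_p)>0$.
\end{itemize}
Exchanging the colors in these three rules reverses the order. So the blue drawing, read upside down, has the same entry order as the red drawing. The same argument with $z'_q$ and $w'_p$ applies to the exit order. Finally, in the upside-down blue drawing, a tent and a chord cross twice exactly if the blue tent starts and ends above the red chord and $F(p,q)>0$. So this drawing is a diagram with the same lenses.
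\end{proof}

By Lemmas~\ref{lem:formula} and~\ref{lem:dual}, both drawings have the same permutation and the same graphs $L(i,j)$. We speak of the \emph{permutation of the box}. Each drawing gives us a way to split the box.

\begin{lemma}\label{lem:cut}
Let $(\Delta,\Delta^*)$ be a box with $N$ sites whose cells have constant complexity. Let a cut that is admissible for $\Delta^*$ split $\Delta$ into two cells $\Delta_1$ and $\Delta_2$. Then $(\Delta_1,\Delta^*)$ and $(\Delta_2,\Delta^*)$ are boxes. In $O(N\log N)$ time, we can find their sites, and we can compute the permutation of $(\Delta,\Delta^*)$ from their permutations. The same holds for a cut of $\Delta^*$ that is admissible for $\Delta$.
\end{lemma}

\begin{proof}
Ranges only shrink, so both pairs are boxes. Their sites are found in $O(N)$ time. We work in the red drawing. All chords and arms lie on curves whose centers have their $x$-coordinate in the range of $\Delta^*$. By~\eqref{eq:cross}, all such curves cross the cut in the same direction, say from $\Delta_1$ to $\Delta_2$. In particular, each wire crosses the cut at most once.

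Let $\Phi$ consist of the piece of the cut in $\Delta$, the part of the entry side on $\partial\Delta_2$, and the part of the exit side on $\partial\Delta_1$. Fix $w\in\Delta^*$. Every level set of $F(\cdot,w)$ that meets $\Delta$ meets $\Phi$ exactly once: at its entry point if it avoids $\Delta_1$, at its exit point if it avoids $\Delta_2$, and on the cut otherwise. So $\Phi$ is a simple curve from pole to pole along which $F(\cdot,w)$ increases. For the same reason, every wire meets $\Phi$ exactly once. We add a thin collar along both sides of $\Delta$ and prolong the wires through it without crossings. Then $\Phi$ is a front. The orders of the wires on the two sides and on $\Phi$ are found by sorting by $F(\cdot,w)$.

Consider the diagram between the entry side and $\Phi$. A wire that avoids $\Delta_1$ has no crossing in it. A tent with its tip in $\Delta_2$ meets $\Delta_1$ only with its left arm, so it is in no lens of this diagram. If we delete these two kinds of wires, what remains is the red drawing of $(\Delta_1,\Delta^*)$, because the points $w_p$ and $w'_p$ have not changed. By Lemma~\ref{lem:perm}, we obtain the permutation of the first diagram from that of $(\Delta_1,\Delta^*)$ in linear time. The second diagram is treated in the same way, and Lemma~\ref{lem:front} completes the computation. For a cut of $\Delta^*$, we argue in the blue drawing and apply Lemma~\ref{lem:dual}.
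\end{proof}

\subsection{The Initial Boxes}\label{sec:initial}

The line $\theta=\pi/2$ is a front of $\W(S)$. It splits $\W(S)$ into two diagrams, each of which covers a quarter turn.

\begin{lemma}\label{lem:initial}
For each of these two diagrams, we can choose $A$, $B$, $\varphi$, and a box of the same type. The box consists of two trapezoids and has $n$ red and $n$ blue sites.
\end{lemma}

\begin{proof}
After an orthogonal change of coordinates, the direction $u(\theta)$ turns from $(-1,1)/\sqrt2$ through $(0,1)$ to $(1,1)/\sqrt2$. The entry order is then given by the numbers
\begin{equation}\label{eq:keys}
y_s-x_s\ \text{ for the red wire of $s$},\qquad y_t-x_t+\sqrt2\ \text{ for the blue wire of $t$}.
\end{equation}
The exit order is given by $y_s+x_s$ and $y_t+x_t+\sqrt2$. The vectors $v$ with $\langle v,u(\theta)\rangle\le1$ throughout the quarter turn are those on or below the graph of the concave function
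\[
\varphi_0(x)=\begin{cases}\sqrt{1-x^2}&\text{if }|x|\le1/\sqrt2,\\ \sqrt2-|x|&\text{otherwise.}\end{cases}
\]
So the red wire of $s$ is above the blue wire of $t$ somewhere if and only if $y_s-y_t>\varphi_0(x_s-x_t)$.

Let $A=S$ and $B=-S$, where $-t$ stands for the blue wire of $t$. For the moment, let $\varphi=\varphi_0$. Then the last condition reads $F(s,-t)>0$. Choose $M\ge1$ with $|x_s|\le M-1$ for all $s\in S$. Let $\Delta$ and $\Delta^*$ be trapezoids with range $[-M,M]$. Their top and bottom curves have centers with $x$-coordinate $M+1$, and they are so far away that all wires run from the left wall to the right wall.

All entry points are determined by values $\varphi_0(x)=\sqrt2+x$ with $x\le-1$. The chord of $-t$ enters $\Delta$ at height $-M+y_t-x_t+\sqrt2$. For a red site $s$, we have $w_s=(-M,\sqrt2-M+x_s-y_s)$, so its tent enters at height $\varphi_0(-2M)-y_{w_s}=-M+y_s-x_s$. This agrees with~\eqref{eq:keys}. The computation for the exit side is symmetric.

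Finally, let $\varphi(x)=\varphi_0(x)-\eps x^2$ for an infinitesimal $\eps>0$. This function is strictly concave. By general position, the two orders and the signs of all $F(s,-t)$ stay the same. By Lemma~\ref{lem:dual}, the box has the required type.
\end{proof}

\section{Computing the Permutation}

We would like to split a box along a hierarchical cutting for the curves of its blue sites. These curves are not admissible, since their centers lie in $\Delta^*$. We will therefore also slice $\Delta^*$ vertically. The main observation is that the number of slices grows only additively along each path of the hierarchy.

\subsection{General Position}\label{sec:genpos}

We need two kinds of genericity, and both are obtained by symbolic perturbation in the style of~\cite{EM90}.

First, the input must be generic. No two sites of $S$ have distance $1$, the wires of $\W(S)$ have distinct heights at $\theta=0,\pi/2,\pi$, and no three curves of sites pass through a common point. To achieve this without changing the graph, we raise the threshold $1$ by an infinitesimal amount, rescale, and move the sites by much smaller independent infinitesimals. The number $\eps$ in Lemma~\ref{lem:initial} is smaller again.

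Second, the cuts must avoid the tips, endpoints, and crossings of the wires, although we define the cuts by sites. For this, we keep two copies of every red and blue site. All cuts are defined from the original copies. The copies that belong to boxes and give rise to wires are displaced by further independent infinitesimals. This does not change the type of the initial boxes. Once the cuts are fixed, a forbidden coincidence occurs only for a null set of displacements. Lastly, $\eta>0$ denotes an infinitesimal that is much smaller than all displacements.

Every test in the algorithm is a semialgebraic predicate of constant complexity in $O(1)$ sites and $O(1)$ infinitesimals, so it takes constant time.

\subsection{Hierarchical Cuttings}

The following lemma is Chazelle's hierarchical cutting~\cite{Cha93}, stated for our curves. We include the short randomized proof. The \emph{vertical decomposition} of a trapezoid by a set of curves is obtained by cutting it along these curves, and then cutting each resulting cell along the vertical lines through its vertices.

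\begin{lemma}\label{lem:cutting}
There is a constant $r\ge 2$ with the following property. Given a trapezoid $\Delta$, a set of $b$ curves, and a number $1\le s\le b$, we can compute in $O(bs)$ expected time a tree of trapezoids with root $\Delta$ and all leaves at depth $\lceil\log_r s\rceil$, such that:
\begin{enumerate}
\item[(a)] the children of a node form its vertical decomposition by $O(1)$ of the curves;
\item[(b)] each node of depth $k$ is crossed by at most $b/r^k$ curves;
\item[(c)] the expected number of nodes of depth $k$ is $O(r^{2k})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a node of depth $k$ that is crossed by $m$ curves, which have $v$ crossings inside it. If $m\le b/r^{k+1}$, its only child is a copy of itself. Otherwise, we draw $h=O(r\log r)$ of the $m$ curves independently at random and form the vertical decomposition. The sets of curves that cross a trapezoid form a set system of bounded VC-dimension. By the $\eps$-net theorem~\cite{HW87}, with probability at least $1/2$ every child is crossed by at most $m/r$ curves. We repeat until this happens, which takes $O(m)$ expected time.

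The expected number of crossings of the accepted sample inside the node is at most $2h^2v/m^2\le 2h^2vr^{2k+2}/b^2$. The number of children is linear in $h$ plus this number of crossings. The values $v$ at one depth sum to at most $b^2/2$. So the expected number $t_k$ of nodes of depth $k$ satisfies $t_{k+1}\le c\,h\,t_k+c\,h^2r^{2k+2}$, for an absolute constant $c$. We choose $r$ so large that $c\,h\le r^2/2$. Then $t_k=O(r^{2k})$, and the total expected time is $O\bigl(\sum_k t_k\,b/r^k\bigr)=O(bs)$.
\end{proof}

We apply the lemma to the original curves. A displaced curve can meet a trapezoid only if the original curve crosses the trapezoid or contains one of its corners. The latter happens for $O(1)$ curves. So each node of depth $k$ meets $O(b/r^k)$ displaced curves.

\subsection{The Algorithm}

The next lemma describes one \emph{round} of the algorithm. Its running time includes both splitting the box and combining the permutations of the parts afterwards. A box without red sites or without blue sites has no lenses, and its permutation is found by sorting.

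\begin{lemma}\label{lem:round}
Let a box consist of two trapezoids and have $a\le n$ red and $b\le n$ blue sites. Let $1\le s\le b$ and $g\ge1$, and put $t=s^2+a/g$. In
\[
O\bigl(a\log^3n+(tb/s)\log n\bigr)
\]
expected time, we can reduce the computation of its permutation to the same task for a family of boxes, each consisting of two trapezoids. Each of them has at most $g$ red and $O(b/s)$ blue sites. In expectation, there are $O(t\log n)$ of them, and their total number of blue sites is $O(tb/s)$. The same holds with the colors exchanged.
\end{lemma}

\begin{proof}
Let $(\Delta,\Delta^*)$ be the box. We apply Lemma~\ref{lem:cutting} to $\Delta$ and the curves of the blue sites, and we process the tree from the top. With each node $\Delta'$ we associate a set of boxes $(\Delta',\Sigma)$, where the cells $\Sigma$ are pairwise disjoint vertical \emph{slices} of $\Delta^*$. The root has the single box $(\Delta,\Delta^*)$.

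Let $R$ be the set of centers of the $O(1)$ curves that subdivide a node $\Delta'$. For each $w\in R$, we cut the slices of this node along the two vertical lines $x=x_w\pm\eta$. Vertical cuts are always admissible. The parts between the two lines contain no displaced blue site, so we solve their boxes by sorting and discard them. The number of remaining slices has grown by at most $|R|$. Moreover, every curve $\gamma_w$ with $w\in R$ is now admissible for every remaining slice. For each such slice, we cut $\Delta'$ along these curves, one after another, and then along the vertical lines of the vertical decomposition. This yields the boxes of the children of $\Delta'$. Each box of $\Delta'$ causes $O(1)$ applications of Lemma~\ref{lem:cut}.

A node of depth $k$ thus has $O(k+1)$ boxes. A red site lies in only one node of depth $k$, so it belongs to $O(k+1)$ boxes at this depth. A blue site belongs to at most one box of a node, because the slices are disjoint. So the boxes of a node have $O(b/r^k)$ blue sites together. Summing over the $O(\log n)$ depths, there are $O(s^2\log n)$ boxes with $O(a\log^2n+bs)$ sites in total, in expectation. By Lemma~\ref{lem:cut} and $s\le b$, this takes $O(a\log^3n+bs\log n)$ expected time.

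It remains to reduce the number of red sites. As long as a box of a leaf has more than $g$ red sites, we halve them by a vertical cut of its cell in the red plane. Suppose that the leaf contains $a'$ red sites. Then each of its $O(\log n)$ boxes is split into $O(1+a'/g)$ boxes, by a recursion of depth $O(\log n)$. Over all boxes that occur in these recursions, the red sites are counted $O(a'\log^2n)$ times, and the blue sites $O((1+a'/g)\,b/s)$ times. The expected sum of $1+a'/g$ over all leaves is $O(t)$. All claims now follow from Lemma~\ref{lem:cut}.
\end{proof}

One round in each plane gives our main result.

\begin{theorem}\label{thm:main}
Let $U(S)$ be the unit disk graph of $n$ sites. A maximum clique of $U(S)$ can be found in $O(n^{4/3}\log^3n)$ expected time.
\end{theorem}

\begin{proof}
Consider one of the two boxes from Lemma~\ref{lem:initial}. We apply Lemma~\ref{lem:round} with $s=g=\lceil n^{1/3}\rceil$, so that $t=O(n^{2/3})$. This takes $O(n^{4/3}\log n)$ expected time. In expectation, it produces $O(n^{2/3}\log n)$ boxes with $O(n^{4/3})$ blue sites in total. Each of these boxes has $O(n^{1/3})$ red sites.

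Consider such a box, with $a\ge1$ red and $b$ blue sites. We apply Lemma~\ref{lem:round} with the colors exchanged and with $s=a$ and $g=1$. In $O(b\log^3n+a^2\log n)$ expected time, this produces $O((a^2+b)\log n)$ boxes with $O(1)$ sites each. We solve each of them in constant time, by Lemmas~\ref{lem:formula} and~\ref{lem:dual}. Summed over all boxes of the first round, the expected time is
\[
O\bigl(n^{4/3}\cdot\log^3n+n^{2/3}\log n\cdot n^{2/3}\log n\bigr)=O(n^{4/3}\log^3n).
\]

We now have the permutations of both initial boxes. Lemma~\ref{lem:front} gives the permutation of $\W(S)$, and Lemma~\ref{lem:clique} gives $\omega$ and a minimizing index $i$.

To find the clique itself, we store all permutations and orders that were computed. Starting from $(i,2n-i)$, we descend through the recursion and find an optimal gap on each front. At the leaves, we find minimum vertex covers directly. We combine them on the way back by Lemma~\ref{lem:front}. Deleting wires that are in no lens, or changing to the other drawing, does not affect these covers. The time is linear in the total size of all boxes. We obtain a minimum vertex cover of $L(i,2n-i)$, and Lemma~\ref{lem:clique} turns it into a maximum clique.
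\end{proof}

\section{Finding a (Smallest) $k$-Clique}

Kaplan et al.~\cite{KKMRSS19} consider two problems for three sites: finding a triangle, and finding a shortest one. Standard grid arguments turn Theorem~\ref{thm:main} into algorithms for analogous problems on $k\ge2$ sites, where we measure a clique by its diameter.

\begin{theorem}\label{thm:k}
A clique of size $k$ in $U(S)$ can be found in $O(n\log n+nk^{1/3}\log^3k)$ expected time, if there is one. A maximum clique can be found in $O(n\log n+n\omega^{1/3}\log^3(2\omega))$ expected time.
\end{theorem}

\begin{proof}
We sort the sites into a grid of side length $1/2$. The sites in one grid square form a clique. So we are done if some square has at least $k$ sites. Otherwise, we apply Theorem~\ref{thm:main} to the $5\times5$ block around each nonempty square. Every clique lies in one of these blocks. Each block has fewer than $25k$ sites, and the block sizes sum to $O(n)$. This gives the first bound. For the second, note that every block has at most $25\omega$ sites.
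\end{proof}

\begin{theorem}\label{thm:diam}
Given $n$ sites in the plane, a subset of $k$ sites with minimum diameter can be found in $O(n\log n+nk^{1/3}\log^4k)$ expected time.
\end{theorem}

\begin{proof}
Let $\rho^*$ be the smallest radius of a disk that contains $k$ sites. Har-Peled and Mazumdar~\cite{HM05} compute a value $\rho\in[\rho^*,2\rho^*]$ in $O(n)$ expected time. We sort the sites into a grid of side length $\rho/2$. Each square fits into a disk of radius less than $\rho^*$, so it has fewer than $k$ sites. An optimal subset has diameter at most $2\rho$, so it lies in the $9\times9$ block around a nonempty square. Each block has $O(k)$ sites, and the block sizes sum to $O(n)$. Hence only $O(n/k)$ blocks have at least $k$ sites.

In each of these blocks, we perform a binary search over the pairwise distances. A step selects a distance of given rank in $O(k^{4/3}\log^2k)$ time~\cite{KS97}. It then applies Theorem~\ref{thm:main} with this distance as the unit. There are $O(\log k)$ steps, so a block takes $O(k^{4/3}\log^4k)$ expected time.
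\end{proof}

\section{Conclusion}

A maximum clique in a unit disk graph can be found in much less time than it may take to list the edges. The exponent $4/3$ is familiar from incidence problems for points and unit circles, but we have no reduction from such a problem, and we prove no lower bound. Is the exponent optimal, or is near-linear time possible? The permutation in Lemma~\ref{lem:perm} exists because every site has weight one, so a subquadratic algorithm for sites with arbitrary weights would need a further idea. It would also be interesting to know whether our method extends to disks with a constant number of different radii.

\end{document}
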